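\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
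\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sfT}{\mathsf T}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Doubled moment graph combinatorics]{Doubled moment graph combinatorics: Hochschild cohomology of the Hecke category and of category $\cO$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the bigraded Hochschild cohomology of the complex anti-spherical Hecke categories of all Weyl groups, and hence of all blocks of category $\cO$, from a doubled version of the Bruhat moment graph. For irreducible Weyl groups we also determine which of these Hecke categories are intrinsically formal.
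\end{abstract}

\maketitle

\section{Introduction}

Kazhdan--Lusztig polynomials count composition factors in category $\cO$, in categories of perverse sheaves on flag varieties, and in Hecke categories. A recurring hope is that the combinatorics behind them sees much more than multiplicities. Two questions test this hope. Can the Bruhat graph tell us the Hochschild cohomology of these categories, and with it their centres, infinitesimal symmetries and deformations? And when one of these algebras turns up as the cohomology of a differential graded algebra, for instance in a Fukaya category, is that differential graded algebra necessarily formal?

Write $\cH_{(W,P)}$ for the basic algebra of the anti-spherical Hecke category of a Weyl group $W$ and a parabolic subgroup $P$. It is best understood for Hermitian symmetric pairs \cite{BDHN}. For Grassmannians \cite{BDHS} and isotropic Grassmannians \cite{Mil1,Mil2} it has an explicit presentation by quiver and relations, and it is isomorphic to an extended Khovanov arc algebra. Stroppel conjectured that the type $A$ arc algebras are intrinsically formal \cite{Str10}. This holds for projective spaces by work of Seidel and Thomas \cite{ST}, and Barmeier and Wang disproved it for all other Grassmannians \cite{BW}. Grimont has recently studied the case of $D_4$ \cite{Gri}. These calculations start from a presentation and concern the second Hochschild cohomology group. Beyond Hermitian symmetric pairs, the centre is known for the blocks of $\cO$ \cite{Soe} and for parabolic blocks in type $A$ \cite{Bru,Str09}, and one graded piece of $\HH^2$ is studied in \cite{BLPPW}. We know of no earlier formula for the whole Hochschild cohomology of category $\cO$.

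In this paper we answer both questions over $\CC$ in every finite Lie type, without using a presentation. Let $\fh$ be the reflection representation of $W$ and let $\bS=\Sym(\fh^*\oplus\fh)$. We label each edge of the Bruhat graph by a root \emph{and} a coroot, and form the ring
\[
\cZ=\Big\{(f_w)\in\bigoplus_{w\in W}\bS\ \Big|\ f_w\equiv f_{s_\alpha w} \bmod (\alpha,\,w^{-1}\alpha^\vee)\text{ for all $w\in W$ and all roots $\alpha$}\Big\}.
\]

\begin{thmA}
For every complex semisimple Lie algebra, the Hochschild cohomology of the principal block of category $\cO$ is
\[
\HH^*(\cO_0)\cong\Tor_*^{\bS}(\cZ,\CC).
\]
The Weyl group acts on the right-hand side, and $\HH^*(\cH_{(W,P)})$ is the subspace on which $P$ acts by the sign character. After regrading, the same subspace is the Hochschild cohomology of the singular block of $\cO$ with stabiliser $P$.
\end{thmA}

These are isomorphisms of bigraded vector spaces, with the degrees given in Theorem \ref{main} and Corollary \ref{singular}; we do not determine the cup product. Thus one minimal free resolution over a polynomial ring gives the answer for all $P$ at once. For example, $\HH^*(\cO_0(\mathfrak{sl}_3))$ has Poincar\'e polynomial $6+6t+7t^2+3t^3+3t^4+2t^5+t^6$.

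We first identify Hochschild cohomology with the compactly supported cohomology of an explicit variety $Y$, using the Radon transform of \cite{BBM}. The cohomology of $Y$ is not pure. The main step is to compare an infinite cover of $Y$ with a moduli space of irregular connections, by means of the Iwasawa decomposition and Boalch's Riemann--Hilbert correspondence \cite{Boa}. The moduli space has a different algebraic structure, for which the cohomology \emph{is} pure.

Several ingredients of this step come from elsewhere. The moduli space is a slope one instance of those of Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBAMY}; they, and Trinh \cite{Tri}, predict a comparison between braid varieties and affine Springer fibres which guided us. Using purity to compute the homology of a quotient by a lattice goes back to Goresky, Kottwitz and MacPherson \cite{GKM}. Deforming in two sets of variables and then arguing by parity and localisation is the strategy of Gorsky and Hogancamp \cite{GH} for the full twist in type $A$.

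Our answer to the second question is that intrinsic formality almost always fails.

\begin{thmB}
Let $W$ be an irreducible Weyl group. Over $\CC$, the algebra $\cH_{(W,P)}$ is intrinsically formal if and only if the Bruhat order on $P\backslash W$ is a total order. In particular, $\cH_{(D_n,A_{n-1})}$ is not intrinsically formal for any $n\geq4$.
\end{thmB}

Apart from $P=W$, the totally ordered cases are $(A_n,A_{n-1})$, $(B_n,B_{n-1})$ and $(G_2,A_1)$. For Grassmannians, Theorem B recovers the result of \cite{BW}. For $(D_4,A_3)$ it conflicts with \cite[Theorem B]{Gri}. We have not traced the source of the disagreement; Example \ref{D4} writes out our deformation in this case, where it can be checked by hand.

\subsection{Structure of this paper.}
Section \ref{comb} introduces the doubled moment graph. Section \ref{hecke} recalls the Hecke category and its realisation by perverse sheaves. In Section \ref{fixed} we express Hochschild cohomology through fixed point varieties and give the precise form of Theorem A. Section \ref{conn} is a digression on meromorphic connections, which supplies the parity result needed for the proof of Theorem A in Section \ref{proof}. Section \ref{formal} proves Theorem B.

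\section{Doubled moment graph combinatorics}\label{comb}

\subsection{Roots and cosets}
Our coefficient field is $\Bbbk=\overline{\QQ}_\ell$. It is isomorphic to $\CC$, but we keep the letter $\CC$ for the ground field of our varieties.

Let $G$ be a simply connected semisimple complex group of rank $r$, with its split form over $\QQ$. Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$, and let $\ft,\fn,\fn^-$ be the Lie algebras of $T,U,U^-$. Let $W$ be the Weyl group, $\Lambda$ the cocharacter lattice of $T$, and $\fh=\Lambda\otimes\Bbbk$. Let $N$ be the number of positive roots and $\delta$ their product.

For a standard parabolic subgroup $P\leq W$, let ${}^PW$ be the set of minimal length representatives of $P\backslash W$ and let $N_P$ be the length of the longest element of $P$. We write $X_P$ for the corresponding partial flag variety, of dimension $d=N-N_P$, and $X=G/B$.

\subsection{The structure algebra}
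Put $S=\Sym\fh^*$, $S^\vee=\Sym\fh$ and $\bS=S\otimes S^\vee$. We bigrade $\bS$ by placing $\fh^*$ in degree $(1,0)$ and $\fh$ in degree $(0,1)$.

\begin{defn}
The {\sf doubled moment graph} has vertex set $W$ and, for each root $\alpha$, an edge joining $w$ to $s_\alpha w$ labelled by the ideal $(\alpha,w^{-1}\alpha^\vee)$ of $\bS$. Its {\sf structure algebra} $\cZ$ consists of the tuples $(f_w)_{w\in W}$ in $\bS$ whose entries at the two ends of each edge are congruent modulo its label.
\end{defn}

We let $W$ act on $\bS$ through the factor $S^\vee$ only. The formula
\begin{equation}\label{action}
(v\cdot f)_w=v(f_{wv})
\end{equation}
then defines a semilinear action of $W$ on the finitely generated bigraded $\bS$-module $\cZ$.

\begin{defn}
We write $\sfT_p^{a,b}$ for the component of degree $(a,b)$ of $\Tor^{\bS}_p(\cZ,\Bbbk)$. It is a representation of $W$.
\end{defn}

\begin{eg}\label{A1}
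In type $A_1$ we have $\cZ\cong\bS\oplus(\alpha,\alpha^\vee)$. The non-zero spaces are $\sfT_0^{0,0}$, $\sfT_0^{0,1}$ and $\sfT_1^{1,1}$, each the trivial representation, and $\sfT_0^{1,0}=\sgn$.
\end{eg}

\begin{eg}\label{A2}
In type $A_2$ the polynomials $\sum_{a,b}\dim\sfT_p^{a,b}x^ay^b$ for $p=0,1,2$ are
\[
1+2(x+y)+2(x+y)^2+x^3+y^3,\qquad xy\big(1+3(x+y)+2(x^2+y^2)\big),\qquad x^2y^2(x+y).
\]
We omit the calculation, as we use it only for illustration.
\end{eg}

\begin{rmk}
Multiplicative versions of these congruences describe the equivariant homology of unramified affine Springer fibres \cite{GKM}. Their relationship with Hilbert schemes and Procesi bundles is studied in \cite{Kiv,BAL}. We do not use these results.
\end{rmk}

\section{The Hecke category}\label{hecke}

\subsection{The algebra and its Koszul dual}
Over $\Bbbk$, the cyclotomic quotient of the diagrammatic Hecke category is the category of Soergel modules \cite{EW}. We can therefore define the algebras of \cite{BDHN,BDHS,Mil1} as follows.

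\begin{defn}
Let $\cH_{(W,1)}$ be the graded endomorphism algebra of the sum of the indecomposable self-dual Soergel modules, with primitive idempotents ${\sf 1}_w$ for $w\in W$. Let $\cH_{(W,P)}$ be its quotient by the ideal generated by the ${\sf 1}_w$ with $w\notin{}^PW$. We write $\HH^{i,j}(\cH_{(W,P)})$ for the part of $\HH^i$ represented by cochains which raise degrees by $j$.
\end{defn}

For a unipotent group $V$ acting on a variety $M$, let $D_V(M)\subset D^b_c(M)$ be the full subcategory of $V$-equivariant complexes, and $\Perv_V(M)$ its perverse heart. We use the following results of Soergel \cite{Soe} and of Beilinson, Ginzburg and Soergel \cite[1.1.3, 3.3.2, 3.4.2, 3.5.2]{BGS}.

\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item The algebra $\cH_{(W,P)}$ is Koszul and isomorphic to its opposite. Its module category is equivalent to the principal block of parabolic category $\cO$, and to $\Perv_U(X_P)$.
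\item The functor $D^b(\Perv_U(X_P))\to D_U(X_P)$ is an equivalence. The same holds for $U\times U$ acting on $X_P\times X_P$.
\item Let $C=H^*(X_P)$, and let $\IC_w$ run over the intersection cohomology complexes of the Schubert varieties in $X_P$. The Koszul dual of $\cH_{(W,P)}$ is
\[
E_{(W,P)}=\Ext^*\Big(\bigoplus_w\IC_w,\bigoplus_w\IC_w\Big)=\End_C\Big(\bigoplus_wH^*(X_P,\IC_w)\Big).
\]
Its module category is the integral block of $\cO$ with stabiliser $P$.
\end{enumerate}

\subsection{Weights}
Fix an automorphism $\sigma$ of $\CC$ which acts on $\Bbbk(-1)$ by a scalar $c$ that is not a root of unity, and fix $c^{1/2}$. Then $\sigma$ acts on the \'etale cohomology of any variety and sheaf defined over $\QQ$. We say that a generalised eigenvector with eigenvalue $c^{m/2}$ has {\sf weight} $m$.

\begin{lem}\label{weights}
The autoequivalence $\sigma^*$ of $\Perv_U(X_P)$ is induced by an automorphism $\phi$ of $\cH_{(W,P)}$. Placing the $c^{-j/2}$-eigenspace of $\phi$ in degree $j$ defines a grading isomorphic to the given one.
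\end{lem}

\begin{proof}
This is the argument of \cite[\S4.4]{BGS}. Each $\IC_w$ is a summand of the direct image of the constant sheaf on a Bott--Samelson variety, which we shift and twist to be self-dual. The Ext groups between such direct images are homology groups of varieties paved by affine spaces over $\QQ$. Hence $\sigma$ acts on $\Ext^i(\IC_w,\IC_{w'})$ by $c^{i/2}$.

Lift the isomorphisms $\sigma^*\IC_w\cong\IC_w$ to the projective covers. This gives an automorphism $\phi$ which is trivial modulo the radical. It acts by $c^{-1/2}$ on $\rad/\rad^2$, which is dual to $\Ext^1$, and so by $c^{-j/2}$ on $\rad^j/\rad^{j+1}$. These scalars are distinct, so the eigenspaces split the radical filtration. Finally, a Koszul algebra is isomorphic to the graded algebra of its radical filtration.
\end{proof}

\section{Fixed point varieties}\label{fixed}

In this section we realise $\HH^*(\cH_{(W,P)})$ as the cohomology of a variety. For a unipotent group $V$ of dimension $n$ with action map $a$, the functor
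\[
\Av^V_!\mathcal F=a_!(\Bbbk_V\boxtimes\mathcal F)[2n](n)
\]
is left adjoint to the inclusion of $D_V$. We write $\Av^V_*$ for the right adjoint. All sheaf functors are derived.

\subsection{The diagonal bimodule}
Let $\Delta:X_P\to X_P\times X_P$ be the diagonal and put $\cK=\Av_!^{U\times1}\Delta_*\Bbbk$. As $\Delta_*\Bbbk$ is equivariant for the diagonal copy of $U$, the complex $\cK$ is $U\times U$-equivariant.

\begin{lem}\label{kernel}
The space $\HH^{i,j}(\cH_{(W,P)})$ is isomorphic to the weight $-j$ part of $\Hom^i(\cK,\cK)$.
\end{lem}

\begin{proof}
Write $\cH=\cH_{(W,P)}$ and let $\mathbb D$ be Verdier duality. By (H1), (H2) and the K\"unneth formula, $\Perv_{U\times U}(X_P\times X_P)$ is the category of $\cH$-bimodules, with $\mathbb DF\boxtimes F'$ corresponding to $\Hom_\Bbbk(F,F')$. By adjunction,
\[
\Hom^*(\cK,\mathbb DF\boxtimes F')=H^*\big(X_P,\Delta^!(\mathbb DF\boxtimes F')\big)=\Hom^*(F,F'),
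\]
naturally in $F$ and $F'$. Take $F=\cH$ and $F'=\cH^*$, so that $\mathbb DF\boxtimes F'$ is an injective cogenerator. The right-hand side lies in degree zero, so $\cK$ is perverse. By naturality its linear dual is the bimodule $\cH^*$. Thus $\cK$ is the bimodule $\cH$, and (H2) gives $\Hom^*(\cK,\cK)=\HH^*(\cH)$.

The functor $\sigma^*$ twists both sides of a bimodule by $\phi$. The isomorphism $\sigma^*\cK\cong\cK$ differs from the one given by $\phi$ by a central unit, and conjugation by a central unit is trivial on $\HH^*(\cH)$. So $\sigma$ acts as $\phi$ does, and Lemma \ref{weights} applies.
\end{proof}

The next lemma is a form of the Radon equivalence of \cite{BBM,Yun}.

\begin{lem}\label{radon}
The functor $\Av_!^{U^-}:D_U(X_P)\to D_{U^-}(X_P)$ is fully faithful.
\end{lem}

\begin{proof}
Let $j_x$ and $j^x$ be the inclusions of the $U$-orbit and the $U^-$-orbit of a $T$-fixed point $x$. Orbits of the two kinds are transversal, and a cocharacter of $T$ contracts each orbit to its fixed point. Let $F$ be $B$-equivariant and $F'$ be $B^-$-equivariant. It follows that, up to shifts, $\Hom^*(F,j^y_*\Bbbk)$ is dual to the costalk of $F$ at $y$, and $\Hom^*(j_{y!}\Bbbk,F')$ is the stalk of $F'$ at $y$.

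Hence $\Av_!^{U^-}$ sends $j_{x*}\Bbbk$ to a shift of $j^x_!\Bbbk$, and its right adjoint $\Av_*^U$ sends $j^x_!\Bbbk$ to a shift of $j_{x*}\Bbbk$. The unit of the adjunction at $j_{x*}\Bbbk$ is non-zero, and so is invertible because $\Hom^*(j_{x*}\Bbbk,j_{x*}\Bbbk)=\Bbbk$. These objects generate $D_U(X_P)$.
\end{proof}

\subsection{The varieties}
Let $\widetilde G=\{(g,yB)\in G\times X\mid y^{-1}gy\in B\}$, let $\pi:\widetilde G\to G$ be the projection, and let $\epsilon(g,yB)$ be the image of $y^{-1}gy$ in $T=B/U$. The map $\pi$ is small and is a $W$-covering over the regular semisimple locus. This defines the Springer action of $W$ on $\pi_*\Bbbk$ \cite{Lus}.

\begin{defn}
The {\sf fixed point variety} of $(W,P)$ is
\[
Y_P=\{(h,x)\in UU^-\times X_P\mid hx=x\}.
\]
We write $Y=\pi^{-1}(UU^-)$ for the case $P=1$.
\end{defn}

\begin{prop}\label{geom}
The variety $Y_P$ is smooth, and $\HH^{i,j}(\cH_{(W,P)})$ is isomorphic to the part of weight $2N+2N_P-j$ in
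\[
H_c^{i+2N+2N_P}(Y_P)=H_c^{i+2N+2N_P}(Y)^P.
\]
\end{prop}

\begin{proof}
Consider $a:U\times U^-\times X_P\to X_P\times X_P$ given by $a(u,v,x)=(ux,vx)$. It is smooth, by the transversality of opposite Schubert cells. The preimage of the diagonal is identified with $Y_P$ by $(u,v,x)\mapsto(uv^{-1},vx)$, so $Y_P$ is smooth.

Put $\cK'=\Av_!^{1\times U^-}\cK=a_!\Bbbk[4N](2N)$. Lemma \ref{radon} and the K\"unneth formula give the first equality below, and adjunction gives the second:
\[
\Hom^*(\cK,\cK)=\Hom^*(\cK',\cK')=H^*(X_P,\Delta^!\cK').
\]
Since $\cK'$ is $U\times U^-$-equivariant and $a$ is smooth, we have $\Delta^!\cK'=\Delta^*\cK'[-2d](-d)$. Base change now gives
\[
\Hom^i(\cK,\cK)=H_c^{i+4N-2d}(Y_P)(2N-d),
\]
compatibly with $\sigma$. As $2N-d=N+N_P$, we may apply Lemma \ref{kernel}.

Finally, the projection $\{(g,x)\in G\times X_P\mid gx=x\}\to G$ is small, and the direct image of $\Bbbk$ under it is $(\pi_*\Bbbk)^P$ \cite{BM}. Restricting to $UU^-$ gives $H_c^*(Y_P)=H_c^*(Y)^P$.
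\end{proof}

\subsection{The formula for $\HH^*(\cH_{(W,P)})$}
We can now state Theorem A precisely. The proof occupies the next two sections.

\begin{thm}\label{main}
For every Weyl group $W$ and parabolic subgroup $P$,
\[
\HH^{i,j}(\cH_{(W,P)})\cong\bigoplus_{p,a,b}\Hom_P(\sgn,\sfT_p^{a,b}),
\]
where the sum is over all $p,a,b$ with $i=2(a-N_P)-p$ and $j=2(b-a+N_P)$.
\end{thm}

\begin{cor}\label{singular}
Every block of category $\cO$ is the module category of some $E_{(W,P)}$. The space $\HH^{i,j}(E_{(W,P)})$ is the sum of the $\Hom_P(\sgn,\sfT_p^{a,b})$ with $i=2b-p$ and $j=2(a-b-N_P)$.
\end{cor}

\begin{proof}
The first statement is (H3) together with \cite[Theorem 11]{Soe}, which reduces arbitrary blocks to integral ones. Koszul duality gives $\HH^{i,j}(\cH_{(W,P)})\cong\HH^{i+j,-j}(E_{(W,P)})$ \cite{Kel}, so the second statement follows from Theorem \ref{main}.
\end{proof}

\begin{eg}
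By Example \ref{A1}, $\HH^{*,*}(\cO_0(\mathfrak{sl}_2))$ has one class in each of the bidegrees $(0,0)$, $(0,2)$, $(1,0)$ and $(2,-2)$. They correspond to the unit, the nilpotent central element, the Euler derivation and Soergel's deformation. Example \ref{A2} gives the polynomial quoted in the introduction.
\end{eg}

\section{Connections}\label{conn}

Before turning to the proof we need a result on the topology of $Y$. Let $R=\Bbbk[\Lambda]$, with basis $e^\nu$ for $\nu\in\Lambda$. Let $\exp:\ft\to T$ be the covering $\lambda\mapsto e^{2\pi i\lambda}$ and put $\cL=\exp_!\Bbbk$, a local system of free $R$-modules of rank one. For a space $M$ with a map $f:M\to T$ we write $\widetilde M=M\times_T\ft$. Thus
\[
R\Gamma_c(\widetilde M)=R\Gamma_c(M,f^*\cL),\qquad R\Gamma_c(\widetilde M)\otimes^L_R\Bbbk=R\Gamma_c(M).
\]
We form $\widetilde Y$ using the map $\epsilon$. This section proves the following.

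\begin{thm}\label{parity}
The groups $H^q_c(\widetilde Y)$ vanish for $q$ odd, and
\[
\dim H_c^*(Y)=\sum_{p,q}\dim\Tor_p^R\big(H^q_c(\widetilde Y),\Bbbk\big).
\]
\end{thm}

\subsection{The Iwasawa decomposition}
Let $\theta$ be a Cartan involution of $G$ with $\theta(T)=T$ and $\theta(U)=U^-$, and let $K$ be its compact fixed subgroup. Write $T=T_cA$, where $T_c=T\cap K$ and $\theta$ inverts $A\cong\mathbb R^r$. Let $\mu:U^-TU\to T$ be the projection to the middle factor. We consider the oriented $4N$-manifold
\[
Y'=\{(kT_c,n)\in K/T_c\times U\mid k^{-1}nk\in U^-B\},
\]
mapped to $T$ by $\mu(k^{-1}nk)$.

\begin{lem}\label{iwasawa}
There is an isomorphism $R\Gamma_c(\widetilde Y)\cong R\Gamma_c(\widetilde{Y'})$ in the derived category of $R$-modules.
\end{lem}

\begin{proof}
Let
\[
Q=\{(gT_c,h)\in G/T_c\times UU^-\mid g^{-1}h\,\theta(g)\in B\},
\]
and let $\tau:Q\to T$ record the image of $g^{-1}h\,\theta(g)$ in $B/U$. We compute $R\Gamma_c(Q,\tau^*\cL)$ in two ways.

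First, write $h=uv$ with $u\in U$ and $v\in U^-$, and put $n=\theta(v)u\in U$. Use the Iwasawa decomposition to write $\theta(v)g=kma$ with $k\in K$, $m\in U^-$ and $a\in A$. Then
\[
g^{-1}h\,\theta(g)=a^{-1}m^{-1}(k^{-1}nk)\,\theta(m)\,a^{-1}.
\]
This lies in $B$ if and only if $k^{-1}nk\in mB$. In that case $m$ is determined by $k$ and $n$, and $\tau=a^{-2}\mu(k^{-1}nk)$. Hence $Q\cong U^-\times A\times Y'$ and
\[
R\Gamma_c(Q,\tau^*\cL)\cong R\Gamma_c(\widetilde{Y'})[-2N-r].
\]

Second, let $\rho:Q\to G/T_c=UA\times K/T_c$ be the projection and put $\mathcal G=\rho_!\tau^*\cL$. Fix $k\in K$. We have $BkB=UkB$ and $B^-kB=U^-kB$, and the orbit maps of $U$ and $U^-$ on $X$ have sections. So for $b\in UA$ we can write
\[
bk=u_b\,k\,\beta_b,\qquad\theta(b)k=v_b\,k\,\beta'_b,
\]
with $u_b\in U$, $v_b\in U^-$ and $\beta_b,\beta_b'\in B$ depending continuously on $b$. The substitution $h\mapsto u_b^{-1}hv_b$ preserves $UU^-$. It identifies $\rho^{-1}(UA\times\{kT_c\})$ with $UA\times\rho^{-1}(kT_c)$, and multiplies $\tau$ by a function of $b$ alone.

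By base change, the cohomology sheaves of $\mathcal G$ are therefore constant on each $UA\times\{kT_c\}$. As $UA\cong\mathbb R^{2N+r}$, the complex $\mathcal G$ is the pullback of its restriction to $K/T_c$ \cite[Proposition 2.7.8]{KS}. Over $K/T_c=X$ we have $\rho^{-1}(K/T_c)=Y$ and $\tau=\epsilon$. Hence
\[
R\Gamma_c(Q,\tau^*\cL)\cong R\Gamma_c(\widetilde Y)[-2N-r].\qedhere
\]
\end{proof}

We next relate $Y'$ to a complex manifold. Let
\[
Z=\{(g,yB)\in U^-B\times X\mid g\in yUy^{-1}\},
\]
an open subset of the Springer resolution, of complex dimension $2N$. Let $Z^\sharp\to Z$ be the pullback of the $T$-torsor $G/U\to X$. Both spaces map to $T$ by $\mu(g)$, and $T$ acts on them by $t(g,y)=(tgt^{-1},ty)$. Write $yU=k^{-1}aU$ with $k\in K$ and $a\in A$, and put $n=kgk^{-1}$. We see that $T_c$ acts freely on $Z^\sharp$ and that
\begin{equation}\label{ZY}
Z^\sharp/T_c\cong Y'\times A
\end{equation}
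compatibly with the maps to $T$.

\subsection{The moduli space}
Fix a faithful representation $V$ of $G$ and a regular element $s\in\ft$ which separates the distinct weights of $V$. We consider germs at $z=0$ of connections
\begin{equation}\label{germ}
\nabla=d-\Big(\frac sz+\xi(z)\Big)\frac{dz}z,\qquad\xi\text{ holomorphic with values in }\operatorname{Lie}G,
\end{equation}
up to holomorphic gauge transformations equal to $1$ at $z=0$. Their classification is as follows; see \cite[\S2 and Appendix A]{Boa}, and also \cite{Sib} for the dependence on parameters.

\begin{thm}[Boalch]\label{boalch}
Let $\nabla$ be as in \eqref{germ}.
\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item There are unique $\lambda\in\ft$ and $\widehat F\in G(\CC[[z]])$ with $\widehat F(0)=1$ such that $\widehat F$ transforms $d-(s/z+\lambda)\,dz/z$ into $\nabla$. They are given by a recursion which is polynomial in the Taylor coefficients of $\xi$.
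\item On a suitable fixed sector of opening greater than $\pi$ there is a unique horizontal section $\Phi=Fz^\lambda e^{-s/z}$ with $F$ asymptotic to $\widehat F$. It varies holomorphically in holomorphic families.
\item Let $g$ be the monodromy of $\Phi$. After replacing $s$ by a $W$-conjugate, the map $\nabla\mapsto(g,\lambda)$ is a bijection from gauge classes to $\{(g,\lambda)\in U^-B\times\ft\mid\mu(g)=\exp\lambda\}$.
\end{enumerate}
\end{thm}

\begin{defn}
Let $\cM$ be the moduli stack of quadruples $(\cE,\iota,\cE_B,\nabla)$, where
\begin{itemize}[leftmargin=*]
\item $\cE$ is a $G$-bundle on $\PP^1$, $\iota$ is a point of its fibre at $0$, and $\cE_B$ is a $B$-reduction of its fibre at $\infty$;
\item $\nabla$ is a connection on $\cE$ away from $0$ and $\infty$, of the form \eqref{germ} in any local trivialisation at $0$ which extends $\iota$;
\item $\nabla$ has at most a simple pole at $\infty$, with residue in the nilradical defined by $\cE_B$.
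\end{itemize}
Let $\cM^\sharp\to\cM$ be the $T$-torsor $\cE_B/U$.
\end{defn}

The map from $\cM$ to the stack of $G$-bundles is representable and of finite type. So $\cM$ is an algebraic stack, locally of finite type. The torus $T$ acts on $\cM$ and $\cM^\sharp$ by changing $\iota$.

The lattice $\Lambda$ also acts algebraically, commuting with $T$. Indeed, Theorem \ref{boalch}(i) gives a formal trivialisation $\widehat F$ of $\cE$ at $0$ in any family. For $\nu\in\Lambda$ we reglue $\cE$ at $0$ so that $\widehat Fz^{-\nu}$ becomes a formal trivialisation \cite{BL}, and take its value at $0$ as the new $\iota$. This replaces $\lambda$ by $\lambda+\nu$ and changes nothing away from $0$.

\begin{lem}\label{smooth}
The stack $\cM$ is a smooth separated algebraic space of dimension $2N$.
\end{lem}

\begin{proof}
We first show that the diagonal is a closed immersion. Take two families over the same base. An isomorphism preserves $\lambda$, so we may restrict to the closed subscheme where the two values of $\lambda$ agree. Since $G$ is closed in $\End V$, the scheme of isomorphisms is closed in the scheme $I$ of horizontal maps $\psi$ between the associated vector bundles with $\psi(0)=1$. Locally on the base, $I$ is defined by inhomogeneous linear equations. It is therefore a closed subscheme of the base, provided that the homogeneous equations have no non-zero solution at any closed point.

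In the formal trivialisations, such a solution is a series $\psi\in z\End(V)[[z]]$ with $z\psi'=[s/z+\lambda,\psi]$. Its components between distinct weight spaces vanish, as one sees from their lowest order terms. Its other components are constant. So $\psi=0$, as required.

Let $\mathcal A\subset\operatorname{ad}\cE$ be the sheaf of sections which vanish at $0$ and preserve $\cE_B$ at $\infty$. By the Killing form, $\mathcal A^\vee\otimes\omega_{\PP^1}$ is the sheaf of $\operatorname{ad}\cE$-valued forms with at most simple poles at $0$ and $\infty$ whose residue at $\infty$ lies in the nilradical. So the deformations of a point of $\cM$ are governed by the complex
\[
\mathcal A\xrightarrow{\ \nabla\ }\mathcal A^\vee\otimes\omega_{\PP^1}.
\]
Its zeroth hypercohomology vanishes, as there are no infinitesimal automorphisms. Its second hypercohomology is Serre dual to the zeroth, so it vanishes too. Hence $\cM$ is smooth of dimension $-2\chi(\mathcal A)=2N$.
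\end{proof}

\begin{prop}\label{RH}
There is a biholomorphism $\cM\to\widetilde Z$ which lifts to an isomorphism of torsors $\cM^\sharp\to\widetilde{Z^\sharp}$. Both maps are $T\times\Lambda$-equivariant, where $\Lambda$ acts on the targets by deck transformations.
\end{prop}

\begin{proof}
Take a point of $\cM$, and let $\Phi,g,\lambda$ be as in Theorem \ref{boalch}. The residue at $\infty$ is nilpotent. Hence $g$ is unipotent, and the single-valued section $\Phi z^{-\log g/2\pi i}$ extends to a holomorphic trivialisation of $\cE$ at $\infty$. In this trivialisation $\cE_B$ is a point $yB\in X$, and the residue condition says that $g\in yUy^{-1}$. This defines a holomorphic map $\cM\to\widetilde Z$ and identifies the two torsors.

Conversely, $(g,\lambda)$ determines the germ at $0$ by Theorem \ref{boalch}(iii), and the germ extends uniquely to $\CC$. If $g$ is unipotent, there is a unique extension over $\infty$ with a simple pole and nilpotent residue, given by the same formula. It is algebraic by GAGA. So our map is bijective. By Lemma \ref{smooth} it is a holomorphic bijection between complex manifolds of the same dimension, and so it is biholomorphic.

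Replacing $\iota$ by $\iota t^{-1}$ replaces $\Phi$ by $\Phi t^{-1}$, which gives $T$-equivariance. Now let $\nu\in\Lambda$ and let $F'$ be a holomorphic trivialisation agreeing with $\widehat F$ to high order. Then $F'z^{-\nu}$ trivialises the reglued bundle, and
\[
\Phi=F'z^{-\nu}\cdot\big(z^\nu F'^{-1}Fz^{-\nu}\big)\,z^{\lambda+\nu}e^{-s/z}.
\]
The bracket is asymptotic to the new formal gauge transformation, so $\Phi$ is still the section given by Theorem \ref{boalch}(ii). Thus $\nu$ sends $(g,y,\lambda)$ to $(g,y,\lambda+\nu)$.
\end{proof}

\subsection{Purity}
We use Deligne's mixed Hodge theory \cite[\S8]{Del}. By passing to smooth hypercovers, it applies to algebraic stacks of finite type and to simplicial objects in them. These weights refer to the algebraic structure of $\cM$, and are different from those of Section \ref{hecke}. Put $\cX=[\cM^\sharp/T]$, where $T$ acts by changing $\iota$.

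\begin{prop}\label{pure}
The stack $\cX$ is an increasing union of open substacks $\cX_n$ of finite type such that $H^q(\cX_n)$ is zero for $q$ odd and pure of weight $q$ for $q$ even.
\end{prop}

\begin{proof}
Let $\operatorname{Bun}$ be the stack of $G$-bundles on $\PP^1$ with $B$-reductions at $0$ and $\infty$. By the Birkhoff decomposition (see \cite[\S1]{HNY}), its points $\cE_w$ are indexed by the affine Weyl group and are locally closed, and those with $\ell(w)\leq n$ form an open substack. Moreover $\operatorname{Aut}\cE_w=T\ltimes U_w$ with $U_w$ unipotent, and $T$ maps isomorphically to $B/U$ at $0$.

The group $B$ acts transitively on $s+\fn$ with stabiliser $T$. So $[\cM/T]$ classifies points of $\operatorname{Bun}$ together with a connection whose leading coefficient at $0$ lies in $s+\fn$ and whose residue at $\infty$ lies in $\fn$. These conditions are affine-linear. If the set $V_w$ of such connections on $\cE_w$ is non-empty, it is therefore an affine space. The part of $[\cM/T]$ over $\cE_w$ is then $[V_w/(T\ltimes U_w)]$, which is smooth with cohomology $H^*(BT)=S$.

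Let $\cM_n\subset\cM$ be the open part with $\ell(w)\leq n$. As $\cM$ is smooth, we can add one stratum at a time using Gysin sequences, and these are short exact by parity. We find that $H_T^*(\cM_n)$ is even, pure, and free of finite rank over $S$.

Let $\cX_n$ be the preimage of $[\cM_n/T]$ in $\cX$; it is a $T$-torsor over $[\cM_n/T]$. By Proposition \ref{RH} this torsor is pulled back from $X$. So $H_T^*(\cM_n)$ is a module over $H_T^*(X)=S\otimes_{S^W}S$, where the second factor acts through the Chern classes of the torsor. It is finite and free over the first factor, and hence over $S^W$. It is therefore a maximal Cohen--Macaulay module over the second factor, and so is free over it. The Chern classes thus form a regular sequence, and $H^*(\cX_n)$ is the quotient of $H^*_T(\cM_n)$ by them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parity}]
By \eqref{ZY} and Proposition \ref{RH}, $\cX$ has the homotopy type of $\widetilde{Y'}$, compatibly with $\Lambda$. Poincar\'e duality and Lemma \ref{iwasawa} give isomorphisms of $\Lambda$-modules
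\[
H_c^{4N-q}(\widetilde Y)\cong H_q(\widetilde{Y'})\cong\varinjlim_nH_q(\cX_n).
\]
These vanish for $q$ odd by Proposition \ref{pure}.

Consider the spectral sequence
\begin{equation}\label{CL}
E^2_{p,q}=H_p\big(\Lambda,H_q(\cX)\big)\Longrightarrow H_{p+q}(Y').
\end{equation}
It is the spectral sequence of the simplicial stack $\Lambda^\bullet\times\cX$, the nerve of the action. This is an increasing union of open simplicial substacks of finite type in each degree: require all vertices of a simplex to lie in $\cX_n$, and all of its edges to lie in a given finite subset of $\Lambda$ containing $0$. So \eqref{CL} is a direct limit of spectral sequences of mixed Hodge structures. Its $q$th row is pure of weight $-q$, so it degenerates at $E^2$.

Finally, $H_p(\Lambda,-)=\Tor_p^R(-,\Bbbk)$, and $\dim H_*(Y')=\dim H_c^*(Y)$ by Poincar\'e duality and Lemma \ref{iwasawa}.
\end{proof}

\section{The Hochschild cohomology of $\cH_{(W,P)}$}\label{proof}

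We begin with three preparatory statements, which identify $H_c^*(\widetilde Y)$. The torus $T$ acts on $Y$ by $t(h,x)=(tht^{-1},tx)$ and preserves $\epsilon$. Its fixed points are the points $(1,wB)$, at which $\epsilon=1$. Let
\[
\bH=H^*_{T,c}(Y,\epsilon^*\cL)
\]
be the equivariant cohomology with compact supports. By Theorem \ref{parity}, $\bH$ is even and free over $S$, and $\bH/\fh^*\bH=H_c^*(\widetilde Y)$. By the localisation theorem, restriction to the fixed points embeds $\bH$ in $\bigoplus_{w\in W}S\otimes R$.

\begin{lem}\label{rankone}
If $G=SL_2$, then $\bH=\{(\alpha f,-\alpha f')\mid f\equiv f'\bmod(\alpha,e^{\alpha^\vee}-1)\}$.
\end{lem}

\begin{proof}
The matrix $h=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$ has trace $2+ab$, and is scalar only when $a=b=0$. So $Y$ is the union of the curve $\{1\}\times\PP^1$ and the open set
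\[
Y^\circ=\{(a,b,\tau)\in\CC^2\times\CC^\times\mid ab=\tau+\tau^{-1}-2,\ (a,b)\neq(0,0)\},
\]
on which $\epsilon=\alpha^\vee(\tau)$. The circle $T_c$ acts on $Y^\circ$ with finite stabilisers, and $(\tau,|a|^2-|b|^2)$ identifies the quotient with $(\CC^\times\times\mathbb R)\setminus\{(1,0)\}$. Hence $H^*_{T,c}(Y^\circ,\epsilon^*\cL)$ is $R$ in degree $1$, is $R/(e^{\alpha^\vee}-1)$ in degree $3$, and vanishes in other degrees.

The module $H^*_T(\PP^1)\otimes R$ is $R$ in degree $0$ and $\alpha^kR\oplus\alpha^kR$ in degree $2k>0$. Since $\bH$ is even, the connecting maps of the long exact sequence are surjective. So $\bH^0=0$, and $\bH^{2k}=\alpha^kR\oplus\alpha^kR$ for $k\geq2$. Also, $\bH^2$ is the kernel of an $R$-linear surjection $\alpha R\oplus\alpha R\to R/(e^{\alpha^\vee}-1)$. This kernel contains the class of the curve $\PP^1$, which restricts to its normal weights $\pm(\alpha,-\alpha)$. This determines the kernel.
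\end{proof}

\begin{prop}\label{GKM}
In general, $\bH$ consists of the tuples $\big((-1)^{\ell(w)}\delta f_w\big)_{w\in W}$ with $f_w\in S\otimes R$ and
\[
f_w\equiv f_{s_\alpha w}\bmod\big(\alpha,\,e^{w^{-1}\alpha^\vee}-1\big)\qquad\text{for all $w\in W$ and all roots $\alpha$.}
\]
\end{prop}

\begin{proof}
We use the argument of Chang and Skjelbred \cite{CS}. Let $Y_\alpha$ be the fixed locus of the identity component of $\ker\alpha$, and let $\bH_\alpha$ be the image of $H^*_{T,c}(Y_\alpha,\epsilon^*\cL)$ in $\bigoplus_wS\otimes R$. Clearly $\bH\subset\bH_\alpha$. By the localisation theorem, $\bH$ agrees with $\bH_\alpha$ at the prime $(\alpha)$ of $S$, and with $\bigoplus_wS\otimes R$ at each height one prime not generated by a root. A free $S$-module is the intersection of its localisations at height one primes. Hence $\bH=\bigcap_\alpha\bH_\alpha$.

For $\alpha>0$, the variety $Y_\alpha$ is a disjoint union of copies of the fixed point variety of $SL_2$, one for each pair $\{w,s_\alpha w\}$. If $w^{-1}\alpha>0$, then $\epsilon=(w^{-1}\alpha^\vee)(\tau)$ on this copy. By Lemma \ref{rankone} and flat base change, a tuple lies in $\bH_\alpha$ if and only if its entries at each such pair have the form $(\alpha f,-\alpha f')$ with $f\equiv f'$ modulo $(\alpha,e^{w^{-1}\alpha^\vee}-1)$. The result follows because $\delta/\alpha$ is a non-zero-divisor modulo this ideal.
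\end{proof}

To keep track of $W$ and of weights we pass to completions. Let $I\subset R$ be the augmentation ideal. We identify the $I$-adic completion $\widehat R$ with the completion of $S^\vee$, by expanding $e^\nu$ as a power series. The local systems $\cL_n=\cL/I^n\cL$ are the usual logarithm sheaves on $T$. They are $W$-equivariant and defined over $\QQ$. In the stalk $\widehat R/I^n$ at $1$, the subspace $\fh=H_1(T)$ has weight $-2$.

Since $\pi$ is small, $\pi_*\epsilon^*\cL_n[\dim G]$ is the intermediate extension of its restriction to the regular semisimple locus. So it carries a Springer action of $W$, which commutes with $\sigma$. As $R\Gamma_c(\widetilde Y)$ is a perfect complex of $R$-modules, we have
\[
\widehat H^q:=\varprojlim_nH_c^q(Y,\epsilon^*\cL_n)=H^q_c(\widetilde Y)\otimes_R\widehat R.
\]
Thus $W$ and $\sigma$ act on $\widehat H^q$. In the same way they act on each $\bH^q\otimes_R\widehat R$.

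\begin{lem}\label{complete}
The module $\cZ$ is free over $S$. Let $\overline{\cZ}_a$ be the part of $\cZ/\fh^*\cZ$ in degrees $(a,*)$. There is an isomorphism of $\widehat R\rtimes W$-modules
\[
\widehat H^{2N+2a}\cong\sgn\otimes\,\overline{\cZ}_a\otimes_{S^\vee}\widehat R
\]
for every integer $a$, under which elements of degree $(a,b)$ have weight $2N+2a-2b$.
\end{lem}

\begin{proof}
The ring $\widehat R$ is flat over both $R$ and $S^\vee$, and in it $e^\nu-1$ is a unit multiple of $\nu$. So Proposition \ref{GKM} identifies $\bH\otimes_R\widehat R$ with $\cZ\otimes_{S^\vee}\widehat R$, shifting cohomological degrees by $2N$. A basis of $\fh^*$ is a regular sequence on $\bH$. It is therefore a regular sequence on the graded module $\cZ$, which is thus free over $S$. Dividing by $\fh^*$ gives the stated isomorphism of $\widehat R$-modules. The weights can be read off at the fixed points, where $\fh^*$, $\fh$ and $\delta$ have weights $2$, $-2$ and $2N$.

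It remains to identify the action of $W$. The $T$-fixed locus of $\widetilde G$ is $T\times W$. Restriction to it gives a map from the equivariant cohomology sheaves of $(\pi_*\epsilon^*\cL_n)|_T$ to local systems on $T$. This map is $W$-equivariant over the regular part of $T$, where $v\in W$ acts by the deck transformation $(t,w)\mapsto(t,wv^{-1})$. Two maps into a local system which agree on a dense open set are equal, so the map is also equivariant at $1\in T$.

Hence $W$ acts on the restrictions to the fixed points of $Y$ by the formula \eqref{action}. The factor $(-1)^{\ell(w)}$ in Proposition \ref{GKM} accounts for the twist by $\sgn$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We recover $H_c^*(Y)$ from the modules $\widehat H^q$ and then apply Proposition \ref{geom}.

\smallskip\noindent{\bf The spectral sequence.}
For $n>r$, the truncated Koszul complex
\[
0\to\textstyle\bigwedge^r\fh\otimes\cL_{n-r}\to\dots\to\fh\otimes\cL_{n-1}\to\cL_n\to\Bbbk\to0
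\]
is an exact sequence of local systems on $T$, equivariant for $W$ and $\sigma$. Applying $\pi_*\epsilon^*[\dim G]$ gives an exact sequence of perverse sheaves on $G$. Taking compactly supported cohomology over $UU^-$ gives a spectral sequence of finite-dimensional spaces, on which $W$ and $\sigma$ act. Inverse limits of finite-dimensional spaces are exact, so in the limit over $n$ we obtain
\[
E_1^{-p,q}=\textstyle\bigwedge^p\fh\otimes\widehat H^q,\qquad E_2^{-p,q}=\Tor^R_p\big(H_c^q(\widetilde Y),\Bbbk\big)\Longrightarrow H_c^{q-p}(Y).
\]

\smallskip\noindent{\bf Degeneration.}
By Theorem \ref{parity}, the odd rows vanish and $E_2$ has the same total dimension as the abutment. So $E_2=E_\infty$. Since $\cZ$ is free over $S$, we have $\Tor^{\bS}_p(\cZ,\Bbbk)=\Tor_p^{S^\vee}(\cZ/\fh^*\cZ,\Bbbk)$. By Lemma \ref{complete}, $H_c^*(Y)$ therefore has a filtration, stable under $W$ and $\sigma$, whose associated graded space is
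\[
\bigoplus_{p,a,b}\sgn\otimes\,\sfT_p^{a,b}.
\]
The summand indexed by $(p,a,b)$ has degree $2N+2a-p$ and weight $2N+2a-2b$.

\smallskip\noindent{\bf Conclusion.}
Take $P$-invariants and compare with Proposition \ref{geom}. The summand $\Hom_P(\sgn,\sfT_p^{a,b})$ contributes to $\HH^{i,j}(\cH_{(W,P)})$ precisely when
\[
i+2N+2N_P=2N+2a-p\qquad\text{and}\qquad2N+2N_P-j=2N+2a-2b.
\]
These are the conditions in the theorem.\qed

\section{Intrinsic formality}\label{formal}

A graded algebra is {\sf intrinsically formal} if every differential graded algebra having it as cohomology is formal. In this section $W$ is irreducible, $E=E_{(W,P)}$ and $C=H^*(X_P)$. As in \cite{BW}, we produce non-formal algebras by deforming the Koszul dual $E$. Our deformations come from $W$-invariant vector fields, and we detect them on the commutative algebra $C=eEe$, where $e$ is the idempotent of the open Schubert cell.

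Write $S^W=\Bbbk[f_1,\dots,f_r]$ and $S^P=\Bbbk[u_1,\dots,u_r]$, with homogeneous generators and with $f_r$ of the largest degree. Then $C=S^P/(f_1,\dots,f_r)$. Let $D_k$ be the gradient of $f_k$ with respect to an invariant form. It is a $W$-equivariant derivation of $S$ with values in the augmentation ideal, so it acts on $C$.

\begin{lem}\label{gradients}
The $C$-module of derivations of $C$ is generated by $D_1,\dots,D_r$.
\end{lem}

\begin{proof}
Let $J=(\partial f_i/\partial u_j)_{i,j}$ and $J'=(D_ku_j)_{j,k}$. The matrix $JJ'=(D_kf_i)_{i,k}$ has entries in $S^W$ with no constant term, and its determinant is a non-zero multiple of $\delta^2$.

We now use a property of the discriminant exploited by Saito \cite{Sai}. The invariants $f_1,\dots,f_{r-1}$ vanish on a regular eigenvector of a Coxeter element, and $\deg\delta^2=r\deg f_r$ \cite[\S\S3.16--3.19]{Hum}. So $\delta^2$ is a non-zero multiple of $f_r^r$ modulo $(f_1,\dots,f_{r-1})$. Over the ring $C'=S^P/(f_1,\dots,f_{r-1})$ we therefore have $JJ'=f_rM$ with $M$ invertible. As $f_r$ is a non-zero-divisor in $C'$, the matrix $J$ is injective on $(C')^r$.

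Let $D$ be a derivation of $C$ and lift $(Du_j)_j$ to $v\in(C')^r$. Then $Jv=f_rv'=JJ'M^{-1}v'$ for some $v'\in(C')^r$. So $v=J'M^{-1}v'$, which expresses $D$ in terms of the $D_k$.
\end{proof}

\begin{lem}\label{lift}
Every homogeneous derivation $D$ of $C=eEe$ extends to a derivation of $E$ of the same degree which kills $E_0$.
\end{lem}

\begin{proof}
A {\sf $D$-connection} on a $C$-module is a linear map $\nabla$ with $\nabla(xm)=D(x)m+x\nabla(m)$. The cohomology of a Bott--Samelson variety is $S\otimes_{S^{s_1}}\cdots S\otimes_{S^{s_n}}\Bbbk$. Since $D_k$ is $W$-equivariant, the Leibniz rule defines a $D_k$-connection on it. By Lemma \ref{gradients} it has a $D$-connection.

Connections pass to direct summands. By the decomposition theorem, each $H^*(X_P,\IC_w)$ therefore has a $D$-connection, which we may take to be homogeneous. On the module $C$ we take $D$ itself. If $\nabla$ is the direct sum of these connections, then $[\nabla,-]$ is the required derivation, by (H3).
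\end{proof}

\begin{lem}\label{wedge}
Suppose that $C$ is not generated by one element. Then there are $h\in C_2$, $u\in C_{2m}$ for some $m$, and a homogeneous derivation $D$ of $C$ of positive degree, such that $hD(u)-m\,uD(h)$ is a non-zero element of the top degree $C_{2d}$.
\end{lem}

\begin{proof}
We have $d\geq3$, since otherwise $X_P$ is a projective space. Let $\mathfrak m$ be the augmentation ideal of $C$. Let $h$ be an ample class, and choose a homogeneous $u$ so that $h$ and $u$ are independent in $\mathfrak m/\mathfrak m^2$. By the hard Lefschetz theorem, $m\leq d/2$.

The K\"ahler form $\omega=h\,du-m\,u\,dh\in\Omega^1_C$ is non-zero, because its differential $(m+1)\,dh\wedge du$ has non-zero image in $\bigwedge^2(\mathfrak m/\mathfrak m^2)$. By Poincar\'e duality, $\Hom_C(\Omega_C^1,C)$ is the linear dual of $\Omega^1_C$. So some homogeneous derivation $D$ sends $\omega$ to a non-zero element of $C_{2d}$. Its degree is $2(d-m-1)>0$.
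\end{proof}

\begin{proof}[Proof of Theorem B]
The Bruhat order on ${}^PW$ is total exactly when there is one element of each length, that is, when $C$ is generated by an ample class $h$.

Suppose that this is the case. Every Schubert variety then has a palindromic Poincar\'e polynomial, and so is rationally smooth \cite{Car}. By (H3), $E$ is the endomorphism algebra of $\bigoplus_{k=0}^d\Bbbk[h]/(h^{k+1})$, just as for $\PP^d$. So $\cH_{(W,P)}$ is the extended arc algebra of $\PP^d$, which is intrinsically formal by \cite{ST}; see \cite[\S1]{BW}.

Otherwise, take $h,u,D$ as in Lemma \ref{wedge}, with $D$ of degree $2n>0$, and extend $D$ to $E$ by Lemma \ref{lift}. For homogeneous $x\in E$ put $|x|=\deg(x)/2n$. Following Coll, Gerstenhaber and Giaquinto \cite{CGG}, define
\[
x*y=x\cdot(1+D)^{-|x|}(y).
\]
The binomial series is finite because $D$ is nilpotent. The product $*$ is associative. Indeed, if $D_y$ and $D_z$ denote $D$ acting on the factors $y$ and $z$, then both $(x*y)*z$ and $x*(y*z)$ are obtained by applying
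\[
(1+D_y+D_z)^{-|x|}(1+D_z)^{-|y|}
\]
to $x\otimes y\otimes z$ and multiplying. Call the resulting algebra $E_*$. It has the same idempotents $E_0$, and its graded algebra for the radical filtration is $E$. The algebra $eE_*e$ is not commutative, since
\[
h*u-u*h=-\tfrac1n\big(hD(u)-m\,uD(h)\big)\neq0.
\]

Let $\Omega$ and $\Omega_*$ be the cobar constructions which compute $\Ext^*(E_0,E_0)$ over $E$ and over $E_*$. They have the same underlying algebra, and their differentials differ by terms which lower the internal degree. By Koszulity, $H^*(\Omega)\cong\cH_{(W,P)}$ lies on the diagonal where the internal degree equals the length, and it is the quotient of the tensor algebra of $E_1^*$ by the image of $E_2^*$. The two differentials agree on $E_1^*$ and $E_2^*$, so we obtain an algebra map $H^*(\Omega)\to H^*(\Omega_*)$. It is an isomorphism, as the spectral sequence of the filtration by internal degree has no room for further differentials.

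The algebra $\Omega$ is formal, since $E$ is Koszul. If $\Omega_*$ were also formal, then the two would be quasi-isomorphic, compatibly with their idempotents. Their categories of perfect modules are the bounded derived categories of $E$ and $E_*$, so we would obtain a derived equivalence matching the simple modules. It would restrict to a Morita equivalence, giving $eE_*e\cong eEe$. This is impossible, as only one of these algebras is commutative. So $\Omega_*$ is a non-formal differential graded algebra with cohomology $\cH_{(W,P)}$.
\end{proof}

\begin{eg}\label{D4}
For $(D_4,A_3)$ the variety $X_P$ is a quadric of dimension six, and
\[
C=\Bbbk[h,u]/(hu,\,u^2+h^6),\qquad\deg h=2,\quad\deg u=6.
\]
After applying triality, we may take $h=x_1$ and $u=x_2x_3x_4$ in the standard coordinates for $D_4$. Let $D$ be the gradient of the invariant $x_1x_2x_3x_4$. Then $D(h)=u$ and $D(u)=h^5$, so
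\[
hD(u)-3uD(h)=4h^6\neq0.
\]
The first order term of $*$ is a Hochschild $2$-cocycle of degree $4$ on $E$. Its restriction to $C$ is not symmetric, so it is not a coboundary. Thus $\HH^{2,4}(E)\neq0$, and equivalently $\HH^{6,-4}(\cH_{(D_4,A_3)})\neq0$. By \cite{ES}, the same holds for the type $D$ arc algebra $\mathbb D_4$.
\end{eg}

\end{document}
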